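\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\DHJ}{DHJ}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\word}{word}
\DeclareMathOperator{\val}{val}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

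\title{A primitive recursive bound for the density Hales--Jewett theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The density Hales--Jewett theorem states that a subset of $\{1,\ldots,k\}^n$ of density
$\delta$ contains a combinatorial line once $n$ is large in terms of $k$ and $\delta$.
The established quantitative proofs of this theorem, and of the multidimensional
Szemer\'edi theorem, climb the Ackermann hierarchy as the pattern grows. We prove that $n$
may be taken to be a primitive recursive function of $k$ and $1/\delta$. The main step is
to construct, for an arbitrary colouring, a random line on which two prescribed points have
the same colour and every point is nearly equidistributed. The construction is an energy
increment argument in the style of quantitative ergodic theory, carried out on towers of
$\sigma$-algebras in which each level is chosen separately on each atom of the level below.
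\end{abstract}

\section{Introduction}

Write $[k]=\{1,\ldots,k\}$. A \emph{combinatorial line} $L$ in $[k]^n$ is given by a word in
$([k]\cup\{*\})^n$ containing at least one $*$. Its points $L(1),\ldots,L(k)$ are obtained by
substituting a letter for $*$. Hales and Jewett \cite{hj} proved that every $r$-colouring of
$[k]^n$ has a monochromatic line if $n$ is large in terms of $k$ and $r$. The corresponding
density statement is due to Furstenberg and Katznelson.

\begin{theorem}[Density Hales--Jewett theorem \cite{fk3}]\label{dhj}
For every $k\ge2$ and $0<\delta\le1$ there is an integer $n\ge1$ such that every subset of
$[k]^n$ of density at least $\delta$ contains a combinatorial line.
\end{theorem}

Let $\DHJ(k,\delta)$ be the least such $n$. By averaging, every larger $n$ works too.
Theorem \ref{dhj} contains Szemer\'edi's theorem \cite{sz} and its multidimensional and IP
versions \cite{fk1,fk2}. To discuss bounds, put
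\[ F_1(t):=2^t,\qquad F_{i+1}(t):=F_i^{(t)}(t), \]
where $F^{(t)}$ is the $t$-fold iterate of $F$. Thus $F_2$ is of tower type. Each $F_i$ is
primitive recursive, whereas $t\mapsto F_t(t)$ is a version of the Ackermann function and is not.

The proofs in \cite{fk1,fk2,fk3} use ergodic theory and supply no bounds. Tao \cite{tao}
turned the ergodic proof of Szemer\'edi's theorem into a finitary energy increment argument,
with bounds of Ackermann type or worse, and proposed doing the same for the theorems of
Furstenberg and Katznelson. Finitary proofs of these were subsequently found. The
multidimensional Szemer\'edi theorem follows from hypergraph regularity
\cite{gowers-reg,nrs,rs}, a tool whose bounds are necessarily of Ackermann type \cite{ms}.
For Theorem \ref{dhj}, the Polymath project \cite{polymath} obtained a bound broadly comparable
to $F_{k-1}(1/\delta)$. Dodos, Kanellopoulos and Tyros \cite{dkt} simplified that proof, and
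singled out the existence of a primitive recursive bound as a fundamental open problem.

Much more is known in special cases. These include arithmetic progressions
\cite{gowers,lss,openai}, corners in the plane \cite{shkredov,jllos}, and lines with $k=3$
\cite{bklm}. For the colouring theorem, Shelah \cite{shelah} found a primitive recursive bound
for all $k$ in 1988. He has recently announced one for the density theorem; we discuss that
preprint in Remark \ref{shelah-rem}. Our main result is the following.

\begin{theorem}[Main theorem]\label{main}
There is an absolute constant $C$ such that for all $k\ge2$ and $0<\delta\le1$, with
$u:=C(k+\lceil1/\delta\rceil)$, we have
\[ \DHJ(k,\delta)\le F_4^{(2k)}(u)\le F_5(u). \]
\end{theorem}

\begin{corollary}[Multidimensional Szemer\'edi theorem]
Let $v_1,\ldots,v_k\in\{-R,\ldots,R\}^d$, and let $n:=F_5(C(k+\lceil2/\delta\rceil))$. If
$N\ge2dRn/\delta$, then every $A\subset[N]^d$ of density at least $\delta$ contains
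$x+tv_1,\ldots,x+tv_k$ for some $x\in\mathbf Z^d$ and some integer $1\le t\le n$.
\end{corollary}

\begin{proof}
For each $w\in[k]^n$ and uniformly random $y\in[N]^d$, the point $y+\sum_iv_{w_i}$ lies in $A$
with probability at least $\delta-dRn/N\ge\delta/2$. Fix $y$ for which this happens for a
proportion at least $\delta/2$ of the words $w$, and apply Theorem \ref{main}.
\end{proof}

The outer layer of the proof is Shelah's induction from \cite{shelah}: pass to a subspace on
which the set cannot distinguish two of the letters, and discard one of them. Each coordinate of
the subspace comes from a line on which two points have the same colour, for a colouring with
very many colours. The pigeonhole principle provides such a line, but says nothing about where
its other $k-2$ points lie, so the density of the set may be lost. We show that the line can be
chosen at random with \emph{all} its points nearly equidistributed (Theorem \ref{lines}). The
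proof of this does not use Theorem \ref{dhj} for any alphabet, and so the bound for $k-1$
letters is never iterated.

\begin{remark}\label{shelah-rem}
The preprint \cite{shelah-new} announces a bound of the type of $F_3$, two levels better than
Theorem \ref{main}, also by merging letters. The version of November 5, 2026 appears to have
a gap in step $\oplus_6$ of its main proof. There the event attached to a word is replaced by an
intersection of $2^h$ events, where $h$ counts the occurrences of the merged letter. The new
events are required to have measure bounded below in terms of the density and the alphabet
alone. But the fibres of a random set of density $\delta$ are nearly independent, so for them
the intersection has measure about $\delta^{2^h}$, and $h$ can be as large as the length of the
word. We do not see how to repair this step, and we use nothing from \cite{shelah-new}. To our
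knowledge Theorem \ref{main} is the first primitive recursive bound with a complete proof. It
improves on \cite{polymath} for every fixed $k\ge6$; we claim no improvement for smaller $k$.
\end{remark}

\begin{remark}
Several ideas are borrowed. Nested energy increments on finite $\sigma$-algebras are used as in
\cite{tao}, and our sated systems are a finitary relative of those of Austin \cite{austin}.
Refining each atom separately is the idea behind the cylinder regularity lemma of Duke, Lefmann
and R\"odl \cite{dlr}, which Gishboliner, Shapira and Wigderson \cite{gsw} extended to
$3$-graphs. The changes of variable in Section \ref{equi-sec} descend from those of Ajtai and
Szemer\'edi \cite{as} and of \cite{polymath}. Lemma \ref{sampling} is a form of the
nondeterministic testability of hypergraph parameters, due to Karpinski and Mark\'o \cite{km}.
We prove it in an appendix, by an argument akin to the finite Aldous--Hoover decomposition
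in \cite{dtv}.
\end{remark}

\section{Reduction to equidistributed lines}

Distances between probability measures are always in total variation. The letter $C$ denotes
large absolute integer constants, which may differ between occurrences.

\begin{theorem}[Equidistributed lines]\label{lines}
Let $k\ge3$, $r\ge1$ and $0<\eps\le1$. There exist
$n\le F_3^{(Ck)}(k+r+\lceil1/\eps\rceil)$ and a probability measure $\mu$ on $[k]^n$ with the
following property. For every $\chi:[k]^n\to[r]$ there is a random line $L$ such that
$\chi(L(k-1))=\chi(L(k))$ always, and the law of each of $L(1),\ldots,L(k)$ is within $\eps$
of $\mu$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{lines}]
Sperner's theorem gives $\DHJ(2,\delta)\le\lceil\delta^{-2}\rceil$. Let $k\ge3$, and put
$T:=\DHJ(k-1,\delta/2)$ and $\eps:=\delta/(2T+2)$. For $t=1,\ldots,T$ in turn, let $n_t,\mu_t$ be
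given by Theorem \ref{lines} for
\[ r_t:=2^{k^{n_1+\cdots+n_{t-1}+T}} \]
colours. Put $n:=n_1+\cdots+n_T$ and $J:=\lceil k^n/\eps^2\rceil$. We claim that
$\DHJ(k,\delta)\le nJ$.

Let $A\subset[k]^{nJ}$ have density at least $\delta$, and split the coordinates into $J$ blocks
of length $n$. Given $w\in[k]^n$, take a uniformly random word and overwrite a random block by
$w$. The density of the resulting law with respect to the uniform measure is $k^n/J$ times the
number of blocks equal to $w$. It has variance at most $k^n/J\le\eps^2$, so the law is within
$\eps$ of uniform. Average over $w$, and then fix the block and the letters outside it. This
gives a section $A'\subset[k]^n$ of $A$ whose $\mu_1\times\cdots\times\mu_T$-measure is at least
$\delta-\eps$.

We choose lines $L_t$ in $[k]^{n_t}$ for $t=T,\ldots,1$. Writing $\upsilon_t$ for the uniform
measure on $\{L_t(1),\ldots,L_t(k-1)\}$, we maintain
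\begin{equation}\label{keep}
 (\mu_1\times\cdots\times\mu_{t-1}\times\upsilon_t\times\cdots\times\upsilon_T)(A')
 \ge\delta-(T-t+2)\eps .
\end{equation}
To choose $L_t$, colour each $w\in[k]^{n_t}$ by the fibre of $A'$ over $w$ inside
$[k]^{n_1+\cdots+n_{t-1}}\times L_{t+1}\times\cdots\times L_T$. There are at most $r_t$ colours.
The random line of Theorem \ref{lines} satisfies \eqref{keep} on average, so some realization
satisfies it.

Let $A'':=\{i\in[k]^T:(L_1(i_1),\ldots,L_T(i_T))\in A'\}$. By the choice of colourings,
membership of $A''$ is unaffected by changing a coordinate from $k-1$ to $k$. By \eqref{keep},
$A''$ has density at least $\delta/2$ in $[k-1]^T$, so it contains a line of $[k-1]^T$. It then
contains the $k$-th point of that line as well. This proves the claim.

Now $nJ\le F_3^{(CkT)}(k+T+\lceil1/\delta\rceil)$. Hence, for a large absolute constant $C'$, the
quantity $v(k,\delta):=C'+k+\lceil1/\delta\rceil+\DHJ(k,\delta)$ satisfies
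$v(k,\delta)\le F_4^{(2)}(v(k-1,\delta/2))$. Since $v(2,\delta/2^{k-2})\le F_4(u)$, the theorem
follows.
\end{proof}

The rest of the paper proves Theorem \ref{lines}.

\section{Overview of proof}

Fix $k,r,\eps$. Put $d:=k-2$ and $V:=\{0,\ldots,d\}$. Identify the alphabet with
$V\cup\{\circ\}$, so that the letters $k-1$ and $k$ become the \emph{blank} $\circ$ and $0$. Put
$M:=C_0^k\lceil1/\eps\rceil$, where $C_0\ge2^{10}$ is a large absolute integer. From now on $O(X)$
denotes a quantity of magnitude at most $C^kX$, with $C$ independent of $C_0$. Thus implied
constants are always less than $M/2$. A real function is \emph{bounded} if it takes values in
$[-1,1]$. We write $t^+:=2^{2^t}$, and $t^{+i}$ for the result of applying this operation $i$ times.

A \emph{face} is a subset $e$ of $V$. Its \emph{rank} is
\[ \rk e:=2|e|-1\ \text{ if }0\in e,\qquad \rk e:=2|e|\ \text{ if }0\notin e. \]
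Rank is strictly increasing under inclusion. The only face of the top rank $P:=2d+1$ is $V$.

\begin{definition}[Towers]
Let $\Omega=\prod_{l\in V}\Omega_l$ be a product of countable probability spaces. An
\emph{$e$-function} is a function of $x\in\Omega$ that depends only on $x_e=(x_l)_{l\in e}$. An
\emph{$e$-function relative to} a $\sigma$-algebra $\B$ is a function that agrees, on each atom of
$\B$, with some $e$-function depending on the atom.

A \emph{tower} of height $h$ consists of \emph{labels} $\ell_e:\Omega\to\Sigma_e$ for
$1\le\rk e\le h$, with each $\Sigma_e$ finite, such that $\ell_e$ is an $e$-function relative to
$\B_{\rk e-1}$. Here $\B_q$ is the $\sigma$-algebra generated by the labels of rank at most $q$.
The \emph{widths} of the tower are $K_q:=\prod_{\rk e=q}|\Sigma_e|$. A tower $\B'$ \emph{refines}
$\B$ if $\B'_q\supset\B_q$ whenever both are defined.
\end{definition}

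To a tower of height $P$ we attach the parameters
\begin{equation}\label{params}
 M_{P+1}:=M,\qquad M_q:=(K_qM_{q+1})^{10},\qquad R_{2j-1}=R_{2j}:=M_{2j-1}.
\end{equation}
The accuracy required at rank $q$ will be $1/M_q$. It does not depend on the widths at lower
ranks, which will be much larger.

We model words as points of a product space. Let $S,D$ be large integers, to be specified, and put
\[ \lambda_{S+1}:=1,\qquad\lambda_s:=D^{40}\lambda_{s+1}^2\quad(0\le s\le S),\qquad
   n:=D^{10}\lambda_0^2 . \]
Let $\Poi(\lambda)$ be the law of the random multiset of elements of $[n]$ whose multiplicities
are independent Poisson variables of mean $\lambda/n$. We call $\lambda$ its \emph{intensity}.
Intensities add under sums of independent multisets, and Pinsker's inequality shows that
\begin{equation}\label{tv}
 \Poi(\lambda\pm\omega)\text{ is within }\omega/\sqrt\lambda\text{ of }\Poi(\lambda).
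\end{equation}
Let $\nu_\lambda:=\Poi(\lambda)\times\Poi(D\lambda)^d$, a measure on tuples
$x=(x_0,\ldots,x_d)$ of multisets. The $i$-th letter of $\word(x)$ is the least $c$ with
$i\in x_c$, or $\circ$ if there is no such $c$. We take $\mu$ to be the law of $\word(x)$ under
$\nu_{\lambda_0}$. Now let a colouring $\chi$ be given.

\begin{definition}[Systems]
At \emph{stage} $s$ we have a \emph{history} $\zeta=(z^{1},\ldots,z^{s})$ with
$z^{i}\sim\nu_{\lambda_{i-1}-\lambda_i}$, and a point $x\sim\nu_{\lambda_s}$, all independent.
A \emph{system} of stage $s$ assigns to each $\zeta$ a tower of height $P$ on the space of
points $x$. The sets $\Sigma_e$ must not depend on $\zeta$, and the top label must be
\[ \ell_V(x)=\chi(\word(z^{1}+\cdots+z^{s}+x))\in[r]. \]
\end{definition}

All functions may depend on $\zeta$, and all conditional expectations are also conditioned on
$\zeta$. Unconditioned expectations include the average over $\zeta$. For $1\le c\le d$, let
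$\Y_c$ be generated by the $x_l$ with $l\ne0,c$, and let $\Sc_c$ be generated by $\Y_c$ and
$x_0+x_c$. Let $\Sc_0$ be trivial. The \emph{energy} of rank $p$ is
\[ \En_p:=\sum_{\rk e=p}\ \sum_{c\in V}\ \sum_{i\in\Sigma_e}
   \E\,\P(\ell_e=i\mid\B_{p-1}\vee\Sc_c)^2 . \]

\begin{definition}[Moves]
A \emph{move of rank $p$} turns a system of stage $s\le S$ into one of stage $s+1$. One writes
$x=z^{s+1}+x'$, keeps the labels of rank at least $p$, and chooses new labels of lower rank,
subject to three conditions.
\begin{itemize}
\item For each value of $(\zeta,z^{s+1})$, the new $\B_{p-1}$ contains the old one.
\item For $q<p$ the new width $K_q$ is at most $R_q^{+10}$, where $R_q$ refers to the old system.
\item The energy $\En_p$ increases by at least $M_p^{-3}$.
\end{itemize}
A system of stage at most $S$ is \emph{sated} if it admits no move.
\end{definition}

Theorem \ref{lines} follows from two sub-theorems. The first is proved in Section
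\ref{energy-sec}, and the second in Sections \ref{ops-sec}--\ref{equi-sec}.

\begin{theorem}[Structure theorem]\label{structure}
Let $S:=F_3^{(2d)}((Mr)^{40})$. For every $D\ge2$ and every $\chi$ there is a sated system with
$M_1\le S$.
\end{theorem}

Given a system of stage $s$, put $\omega:=D^{10}\lambda_{s+1}$, and let $W\sim\Poi(\omega)$ be
independent of $(\zeta,x)$. This will be the set of wildcards. Write $a:=x$, and for $c\in V$
let $a^c$ be the result of adding $W$ to coordinate $c$ of $a$. We abbreviate $a^0$ as $b$.

\begin{theorem}[Equidistribution theorem]\label{equi}
There is an integer $D$ with $S\le D\le F_1^{(C)}(S)$, depending only on $k$ and $S$, with the
following property. For every sated system with $M_1\le S$ there is a weight
$0\le w(\zeta,x,W)\le S$ which vanishes unless $\ell_V(a)=\ell_V(b)$, and which satisfies
\[ \E\,|\E(w\mid y)-1|\le1/M\qquad\text{for each of }y=a,a^0,\ldots,a^d. \]
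\end{theorem}

\begin{proof}[Proof of Theorem \ref{lines}]
Take $S$, $D$, a system and $w$ from these theorems. Then $n$ obeys the required bound, and
$\mu$ does not depend on $\chi$. Put $z:=z^{1}+\cdots+z^{s}$. Let $G$ be the event that
$W\ne\emptyset$ and that $W+\sum_c(z_c+x_c)$ has no repeated element. This multiset has intensity
at most $D^2\lambda_0$, so $G$ fails with probability at most $e^{-\omega}+D^{-6}\le1/(MS)$.

On $G$, the words of $z+a,z+a^0,\ldots,z+a^d$ form a line. Sample $(\zeta,x,W)$ with density
proportional to $w\one_G$. Then the points with letters $\circ$ and $0$ have the same colour. The
weighting changes the law of each $(\zeta,y)$ by at most $C/M$. Before weighting, the law of
$\word(z+y)$ was within $D^{-10}$ of $\mu$, by \eqref{tv}.
\end{proof}

\section{The energy incrementation argument}\label{energy-sec}

\begin{proof}[Proof of Theorem \ref{structure}]
Start at stage $0$ with $K_q=1$ for $q<P$, and make moves for as long as possible. It suffices to
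show that at most $S$ moves are made and that $M_1\le S$ throughout.

We have $0\le\En_p\le k2^k\le M$. A move of rank $p$ does not change $K_q$ or $M_q$ for $q\ge p$.
It does not decrease any summand of $\En_q$ for $q\ge p$, since the $\sigma$-algebras being
conditioned on only grow. So a stretch of the process with no move of rank above $p$ contains at
most $M_p^4$ moves of rank $p$.

For $j=d+1,\ldots,1$ we find a number $t_j$ that bounds both the number of moves of rank at least
$2j-1$ and all values of $M_{2j-1}$. We may take $t_{d+1}:=M_P^4=(Mr)^{40}$. Suppose that
$t=t_{j+1}$ has been found. The moves of rank above $2j$ cut the process into at most $t+1$ phases.

Suppose that $\max(t,M_{2j-1})\le u$ at the start of a phase. During the phase $M_{2j}\le u$ is
constant, so there are at most $u^4$ moves of rank $2j$. Only these, and the move that ends the
phase, can change $M_{2j-1}$. By \eqref{params}, each of them takes it from a value $v$ to at most
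\[ (uv^{+10})^{110}\le F_1^{(21)}(\max(u,v)). \]
Hence $M_{2j-1}\le F_1^{(21(u^4+1))}(u)\le F_2^{(2)}(u)$ up to and including the start of the next
phase. Initially $M_{2j-1}\le t^{100}\le F_2(t)$. Therefore $M_{2j-1}\le B:=F_2^{(2t+3)}(t)$ at
all times, and there are at most $(t+1)(B^4+1)^2$ moves of rank at least $2j-1$. So we may take
$t_j:=F_3^{(2)}(t)$, which gives $t_1=S$.
\end{proof}

\begin{remark}
In the hypergraph regularity lemma, the cost of refining one level depends on the number of
cells at the levels below it. That feedback produces Ackermann growth. Here the widths at ranks
$2j-1$ and $2j$ are never affected by the widths at lower ranks. It remains to show that such
restricted moves are enough.
\end{remark}

\section{Operations on towers}\label{ops-sec}

In this section $\Omega$ is any product of countable probability spaces, and towers have height
$h\le P$. Let $R_1\ge\cdots\ge R_h\ge2^{10k}$ be arbitrary integers. We say that a tower has width
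at most $R$ if $K_q\le R_q$ for all $q$. If $h=0$, read $1/R_h$ as $0$. The pullback of a tower
under a coordinatewise map is a tower. Two towers can be \emph{joined} by pairing their labels,
which multiplies their widths.

\begin{lemma}[Absorption]\label{absorb}
Let $\B$ have width at most $R$. For each face $g$ of rank at most $h$, let $\theta_g$ be a
$\pm1$-valued $g$-function relative to $\B_h$. Then $\B$ has a refinement $\B'$ of width at most
$R^+$ such that every $\theta_g$ is $\B'_h$-measurable.
\end{lemma}

\begin{proof}
The function $\theta_\emptyset$ is already measurable. Let $\rk g=q\ge1$. Each atom of $\B_{q-1}$
contains at most $R_q^h$ atoms of $\B_h$, and each of these specifies a $\pm1$-valued
$g$-function. Append the values of all these $g$-functions to $\ell_g$. The new width is at most
$R_q2^{2^kR_q^h}\le R_q^+$.
\end{proof}

The next lemma performs rejection sampling one rank at a time. The event being conditioned on
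may be extremely rare because of the low ranks, but this costs nothing at the high ranks.

\begin{lemma}[Selection]\label{select}
Let $\tau$ be a discrete random variable. For each value of $\tau$, let $\B^\tau$ be a tower of
width at most $R$, with sets $\Sigma_e$ independent of $\tau$. Let
$\Omega=E^\tau_0\supset\cdots\supset E^\tau_h$, with $E_q^\tau\in\B_q^\tau$. Then there are a
random tower $\B'$ of width at most $R^+$ and a random, partially defined, $\B'_h$-measurable
function $x\mapsto\tau(x)$ such that the following hold for each $x$.
\begin{itemize}
\item[(i)] Given that it is defined, $\tau(x)$ has the law of $\tau$ conditioned on $x\in E_h^\tau$.
\item[(ii)] If $\P_\tau(x\in E_q^\tau)\ge\P_\tau(x\in E_{q-1}^\tau)/R_q$ for $1\le q\le h$, then
$\tau(x)$ is undefined with probability at most $1/R_h$.
\end{itemize}
\end{lemma}

\begin{proof}
Draw $\prod_qR_q^2$ independent copies of $\tau$, and call them the candidates of generation $0$.
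For $q=1,\ldots,h$, divide the candidates of generation $q-1$ into fixed groups of size $R_q^2$.
Each group yields one candidate of generation $q$: its first member $\tau$ that is defined and has
$x\in E_q^\tau$. If there is no such member, the new candidate is undefined. Let $\tau(x)$ be the
single candidate of generation $h$.

By induction, a candidate of generation $q$, if defined, has the law of $\tau$ conditioned on
$x\in E^\tau_q$. Under the hypothesis of (ii) it is undefined with probability at most
$(1-1/(2R_q))^{R_q^2}\le1/R_q$, again by induction.

At rank $q$, let $\B'$ record the rank $q$ labels of $\B^\tau$ for every candidate $\tau$ of
generation $q-1$, using a fixed symbol for undefined candidates. By induction, an atom of
$\B'_{q-1}$ determines these candidates and, for each of them, the atom of $\B_{q-1}^\tau$
containing $x$. So $\B'$ is a tower. There are at most $R_q^{2h}$ candidates of generation $q-1$,
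so the width at rank $q$ is at most $R_q^{R_q^{2h}}\le R_q^+$.
\end{proof}

\begin{lemma}[Resampling]\label{resample}
Let $\B$ have width at most $R$, and let $u$ be a face. There are a random refinement $\B'$ of
width at most $R^{+2}$ and a random partial map $\rho:\Omega\to\Omega$ such that:
\begin{itemize}
\item[(i)] $\rho(x)_u=x_u$, and $\rho(x)$ lies in the same atom of $\B_h$ as $x$;
\item[(ii)] the domain of $\rho$ and the function $\rho(x)_{V\setminus u}$ are $\B'_h$-measurable;
\item[(iii)] for random $x$, the point $\rho(x)$ is undefined with probability at most
$(h+1)/R_h$, and $\P(\rho(x)\in A)\le\P(x\in A)$ for every $A\subset\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\tau$ be a random point of $\prod_{l\notin u}\Omega_l$. Let $\B^\tau$ be the join of $\B$
with its pullback under $x\mapsto(x_u,\tau)$. Let $E^\tau_q$ be the set of $x$ that lie in the
same atom of $\B_q$ as $(x_u,\tau)$. Apply Lemma \ref{select} with $R^2$ in place of $R$, join the
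resulting tower with $\B$, and put $\rho(x):=(x_u,\tau(x))$. Then (i) and (ii) hold.

The ratio $\P_\tau(x\in E_q^\tau)/\P_\tau(x\in E_{q-1}^\tau)$ is the conditional probability of
the rank $q$ labels of $x$, given $x_u$ and the lower labels. These labels take at most $R_q$
joint values, so the ratio is below $R_q^{-2}$ with probability at most $1/R_q$. This gives the
first part of (iii). Given that it is defined, $\rho(x)$ is a fresh sample conditioned on $x_u$
and on the atom of $\B_h$. Such resampling preserves the measure, which gives the second part.
\end{proof}

We also need to transfer labels from a random finite subproduct to the whole space. A \emph{grid}
of size $N$ is given by independent samples $\xi_l(t)\in\Omega_l$, for $l\in V$ and $t\in[N]$. We
regard it as the product space $[N]^V$ with uniform measure, and pull functions back to it by
$t\mapsto\xi(t):=(\xi_l(t_l))_{l\in V}$.

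\begin{lemma}[Sampling]\label{sampling}
For $K\ge2$ and $0<\eta\le1$ there is $N=N(k,K,\eta)\le F_1^{(C)}(k+K+\lceil1/\eta\rceil)$ with
the following property. Let $\Sigma_e$ $(e\subset V)$ be nonempty sets of size at most $K$, and
let $F$ be a bounded function on $\Omega\times\prod_e\Sigma_e$. Put
\[ \val(F):=\sup\,\E_xF\big(x,(L_e(x))_{e\subset V}\big), \]
where each $L_e$ ranges over the $\Sigma_e$-valued $e$-functions. If $F_\xi$ is the pullback of
$F$ to a random grid of size $N$, then $\E\val(F_\xi)\le\val(F)+\eta$.
\end{lemma}

The proof is in the appendix.

\section{Uniformity in a sated system}

From now on put $N:=N(k,S^{+10},1/(4S))$ and $D:=S^2+N$. Fix a sated system of stage $s$ with
$M_1\le S$, and let $R$ be as in \eqref{params}. Write $\lambda:=\lambda_s$ and
$\lambda':=\lambda_{s+1}$, and decompose $x=z+x'$ with $z\sim\nu_{\lambda-\lambda'}$ and
$x'\sim\nu_{\lambda'}$ independent. For fixed $(\zeta,z)$, we call the space of points $x'$ a
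\emph{fibre}. A \emph{grid} will mean a grid of size $N$ in a fibre. Functions of $x$, and the
tower $\B$, pull back to every fibre and every grid.

\begin{definition}[Tests]
Let $e$ have rank $p\ge1$, let $c\in V$, and put $u:=e\cup\{0,c\}$. An \emph{$(e,c)$-test} on a
fibre is a function
\[ T=\beta\prod_{g:\ \rk(g\cap u)<p}\theta_g . \]
Here, for some tower $\C$ of height $p-1$ and width at most $R^{+2}$ refining $\B$, each
$\theta_g$ is a bounded $g$-function relative to $\C_{p-1}$, and $\beta$ is bounded and
$\C_{p-1}\vee\Sc_c$-measurable. When $c=0$ the same definition applies on a grid.
\end{definition}

\begin{proposition}[Labels are uniform]\label{uniform}
Let $\rk e=p\ge1$, $i\in\Sigma_e$ and $c\in V$. Put $I:=\one_{\ell_e=i}$,
$G:=\E(I\mid\B_{p-1}\vee\Sc_c)$ and $f:=I-G$. Then
\[ \E\sup_T|\langle f,T\rangle|\le1/M_p, \]
where the expectation is over fibres, the inner product is taken on the fibre, and $T$ ranges over
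$(e,c)$-tests. If $c=0$, the same holds with grids in place of fibres.
\end{proposition}

\begin{proof}
Put $\eta:=1/M_p$. If the claim fails, we can choose a test $T$ on each fibre or grid so that
$\E\langle f,T\rangle\ge\eta$. By multilinearity we may assume that the $\theta_g$ are
$\pm1$-valued. Apply Lemma \ref{resample} to $\C$ and $u$. The map $\rho$ is undefined with
probability at most $\eta^2/2$. On its domain, $\theta_g\circ\rho$ is a $(g\cap u)$-function
relative to the top $\sigma$-algebra of the new tower. By Lemma \ref{absorb} there is a further
refinement $\C'$, of height $p-1$ and width at most $R^{+5}$, that makes
$\prod_g\theta_g\circ\rho$ measurable.

Since $e\subset u$, we have $I\circ\rho=I$ on the domain of $\rho$. Since $0,c\in u$, composition
with $\rho$ takes $\C_{p-1}\vee\Sc_c$-measurable functions to $\C'_{p-1}\vee\Sc_c$-measurable
ones. We extend all such compositions by zero.

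In the case of fibres, the function $H:=(G+\eta T)\circ\rho$ is therefore
$\C'_{p-1}\vee\Sc_c$-measurable. By Lemma \ref{resample}(iii),
\[ \E|I-H|^2\le\E|f-\eta T|^2+\eta^2/2\le\E f^2-\eta^2/2 . \]
Fix the random choices on each fibre so that this inequality persists.

In the case of grids we have $c=0$, so $f\circ\rho=f$ on the domain of $\rho$. Thus $f$ has average
correlation at least $\eta-\eta^2/2$ with the $\C'_{p-1}$-measurable function $T\circ\rho$, and
hence with some $\pm1$-valued $\C'_{p-1}$-measurable function $U$. Enlarge each label set of rank
$q$ to size $R_q^{+5}$. Encode the label at $g$ by the $g$-function $L_g$ that lists its value for
every possible string of lower labels. Let $L_\emptyset$ list the value of $U$ for every string of
labels. These lists take at most $S^{+10}$ values. Conversely, on any product space, any such
$g$-functions $L_g$ define a tower and a measurable $\pm1$-valued function $U$.

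Lemma \ref{sampling}, applied to the payoff $fU$, now gives a tower and a function $U$ on each
\emph{fibre} with $\E fU\ge\eta/2$. Let $\C'$ be the join of this tower with the ranks of $\B$
below $p$. It has width at most $R^{+7}$, and the $\C'_{p-1}$-measurable function $H:=G+\eta U/2$
satisfies $\E|I-H|^2\le\E f^2-\eta^2/4$.

In either case, replace the labels of rank below $p$ by those of $\C'$. By Pythagoras' theorem the
summand $(e,c,i)$ of $\En_p$ increases by at least $\eta^2/4\ge M_p^{-3}$, and no summand
decreases. This is a move, contradicting satedness.
\end{proof}

We shall use a standard estimate, which says that a small random part of a random set carries
little information about any given function of it.

\begin{lemma}[Thinning]\label{thin}
Let $F$ be bounded and let $J\ge1$ be an integer. Then $\E|\E(F(W)\mid W')-\E F(W)|\le J^{-1/2}$ in
each of the following cases.
\begin{itemize}
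\item[(i)] $W=W'+W''$ is a sum of independent Poisson multisets, and the intensity of $W'$ is at
most $1/J$ times that of $W$.
\item[(ii)] $W$ is a random subset of a finite set with independent inclusions, and $W'$ retains
each element of $W$ independently with a fixed probability at most $1/J$.
\end{itemize}
\end{lemma}

\begin{proof}
In (i), split $W$ into $J$ independent, identically distributed pieces, the first containing $W'$.
The projections of $F-\E F$ to functions of the individual pieces are orthogonal and have equal
norms, so Bessel's inequality applies. In (ii), the indicators of $v\in W$ and $v\in W'$ have
correlation at most $J^{-1/2}$. Conditioning on $W'$ therefore sends the element of the
orthonormal product basis indexed by a set $A$ to the corresponding element for $W'$, multiplied
by at most $J^{-|A|/2}$.
\end{proof}

Because $x_c$ has much larger intensity than $x_0$, the variables $x_0$ and $x_0+x_c$ are nearly
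independent when tested against product functions. The next proposition says that this remains
true inside the atoms of the tower. It is the reason for ranking a face that contains $0$ just
below the faces of the same size that do not.

\begin{proposition}[Relative independence]\label{indep}
Let $1\le c\le d$ and $0\le p\le P$. If $\alpha$ is a bounded $(V\setminus\{c\})$-function relative
to $\B_p$, then
\[ \E\,|\E(\alpha\mid\B_p\vee\Sc_c)-\E(\alpha\mid\B_p\vee\Y_c)|\le1/M_{p+1}. \]
\end{proposition}

\begin{proof}
We induct on $p$. For $p=0$, condition on $\Y_c$ and test against a bounded function of
$x_0+x_c$. Lemma \ref{thin}(i) gives the bound $(D+1)^{-1/2}\le1/M_1$.

Let $p\ge1$. Subtract $\E(\alpha\mid\B_p\vee\Y_c)$ from $\alpha$ and halve, so that this conditional
expectation vanishes. It suffices to show that $\E\alpha\beta=O(K_p/M_p)$ for every bounded
$\B_p\vee\Sc_c$-measurable $\beta$.

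Fix one of the $K_p$ patterns $(i_e)_{\rk e=p}$, and let $I$ be the indicator that the rank $p$
labels take these values. Write $I=I'\prod_{e\ni c}\one_{\ell_e=i_e}$, where $I'$ accounts for the
faces of rank $p$ that omit $c$. On the support of $I$, the function $\alpha$ agrees with a bounded
$(V\setminus\{c\})$-function $\alpha'$ relative to $\B_{p-1}$, and $\beta$ agrees with a bounded
$\B_{p-1}\vee\Sc_c$-measurable function $\beta'$. So it suffices to show that
$\E I\alpha'\beta'=O(1/M_p)$ for every such $\beta'$.

In this expectation, replace the factors $\one_{\ell_e=i_e}$ with $c\in e$, one at a time, by their
conditional expectations $G_e$ on $\B_{p-1}\vee\Sc_c$. At each step the remaining factors form an
$(e,c)$-test. Indeed, $u=e\cup\{0\}$, and every other face of rank $p$ meets $u$ in a proper subset
of $e$. Also $I'\alpha'$ is a relative $(V\setminus\{c\})$-function, and $u\setminus\{c\}$ has rank
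$p-2$ if $0\in e$ and rank $p-1$ otherwise. By Proposition \ref{uniform}, each step costs at most
$1/M_p$.

Put $G:=\prod_{e\ni c}G_e\ge0$ and $A:=\E(I'\alpha'\mid\B_{p-1}\vee\Y_c)$. The induction hypothesis
gives
\begin{equation}\label{rankone}
 \E I\alpha'\beta'=\E I'\alpha'G\beta'+O(1/M_p)=\E AG\beta'+O(1/M_p).
\end{equation}
Take first $\beta'=\operatorname{sgn}A$. Then $I\beta'$ is $\B_p\vee\Y_c$-measurable, so the
left-hand side is $\E I\alpha\beta'=0$. Hence $\E|A|G=O(1/M_p)$. Inserting this into
\eqref{rankone} gives the claim for every $\beta'$.
\end{proof}

\section{Proof of the equidistribution theorem}\label{equi-sec}

The weight will condition $a$ and $b$ to have the same labels. For $0\le j\le d+1$, let $E_j$ be the
event that $a$ and $b$ have the same labels in all ranks up to $2j-1$. Faces of even rank omit $0$,
and $a,b$ differ only in coordinate $0$. So on $E_j$ the labels of rank $2j$ agree automatically.

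Let $p=2j-1$ and $H_p:=K_pM_{p+1}$, so that $M_p=H_p^{10}$. For a pattern $i=(i_e)_{\rk e=p}$ write
\[ I_e:=\one_{\ell_e=i_e},\qquad\pi_e:=\E(I_e\mid\B_{p-1}),\qquad f_e:=I_e-\pi_e . \]
For a set $\A$ of faces of rank $p$, put $I_\A:=\prod_{e\in\A}I_e$ and
$\pi_\A:=\prod_{e\in\A}\pi_e$. We omit the subscript when $\A$ consists of all faces of rank $p$.
Define $\kappa_0:=1$ and
\[ \kappa_j:=\kappa_{j-1}\sum_i\frac{\one_{\pi\ge H_p^{-2}}}{\pi}\,I,\qquad
   w_j:=\kappa_j(a)\one_{E_j}=\kappa_j(b)\one_{E_j}. \]
Then $0\le\kappa_j\le H_p^2\kappa_{j-1}$, and so $w_j\le M_1\le S$. We shall prove by induction on
$j$ that
\begin{equation}\label{goal}
 \Delta_j:=\max_{y=a,a^0,\ldots,a^d}\E\,|\E(w_j\mid y)-1|\le1/M_{2j}\qquad(1\le j\le d+1).
\end{equation}
Note that $w_0=1$ and $\Delta_0=0$. The case $j=d+1$ is Theorem \ref{equi}, with $w:=w_{d+1}$.

Fix $j$ and $p=2j-1$, and assume \eqref{goal} for smaller indices. For $1\le c\le d$, let $\N_c$ be
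the set of faces of rank $p$ that omit $c$. To control the point $a^c$, we remove at $a$ the labels
whose faces contain $c$, and remove the others at $b$.

\begin{lemma}[Removing one label]\label{remove}
Fix a pattern $i$, a set $\A$ of faces of rank $p$, a face $e\notin\A$ of rank $p$, and
$1\le c\le d$. Let $\sigma,\phi,\psi$ be bounded functions, with $\sigma$ measurable in
$\B_{p-1}$, and put $Z:=\sigma f_eI_\A$. Then each of the following is $O(1/M_p)$:
\begin{itemize}
\item[(A)] $\E\,w_{j-1}Z(a)\phi(b)\psi(a^c)$, provided that $c\in e$ or $\psi=1$;
\item[(B)] $\E\,w_{j-1}Z(b)\phi(a)$;
\item[(C)] $\E\,w_{j-1}Z(b)I_{\N_c}(a)\psi(a^c)$, provided that $\A\cup\{e\}\subset\N_c$.
\end{itemize}
\end{lemma}

\begin{proof}
Call the argument of $Z$ the \emph{moving point}, and call the other one of $a,b$ its
\emph{partner}. We first change variables so that the moving point runs over a grid or a fibre,
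while the rest of the line is specified by an independent variable $\tau$. We also check that
\begin{equation}\label{normal}
 \E\,|\E_\tau w_l-1|\le1/M_p\qquad(0\le l<j).
\end{equation}
For these $l$, the induction hypothesis gives $\Delta_l\le M_p^{-10}$.

\emph{Change of variables for \textup{(A)}.} Take a random grid $\xi$ and a uniform
$t\in[N]^V$, and put
\[ a:=z+\xi(t),\qquad W':=\sum_{t'\ne t_0}\xi_0(t')+\sum_{t'\ne t_c}\xi_c(t'),\qquad W:=W'+\tau . \]
The intensity of $W'$ is $(N-1)(D+1)\lambda'\le D^{-8}\omega$, and $\tau$ is an independent Poisson
multiset that brings the total to $\omega$. For each $t$, the multiset $W'$ is independent of
$(\zeta,a)$, so $(\zeta,a,W)$ has the correct law. Fix $\zeta,z,\xi,\tau$. Then
\begin{equation}\label{dep-a}
 b_0=a_0+W\text{ depends only on }t_c,\qquad(a^c)_c=a_c+W\text{ depends only on }t_0 .
\end{equation}
By Lemma \ref{thin}(i), $\E_\tau w_l$ is within $SD^{-4}$ of $\E(w_l\mid a)$ in $L^1$. This gives
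\eqref{normal}.

\emph{Change of variables for \textup{(B)} and \textup{(C)}.} Put $b:=z+x'$. Let $\tau$ retain each
point of $z_0$ independently with probability $(\omega-\lambda')/(\lambda-\lambda')$, and put
$W:=\tau+x'_0$. Then
\begin{equation}\label{dep-b}
 a_0=z_0-\tau,\qquad(a^c)_c=z_c+\tau+x'_0+x'_c .
\end{equation}
Here $(\zeta,a,W)$ has the correct law, except that $a_0$ has intensity $\lambda-\omega$. By
\eqref{tv} this changes the law by at most $D^{-10}$, and so changes $\Delta_l$ and the expectations
(B), (C) by $O(SD^{-10})$, which is negligible. Given $b$, regard the points of $b_0$ as distinct.
They lie in $W$ independently, and each point of $W$ lies in $x_0'$ independently with probability
$D^{-10}$. By Lemma \ref{thin}(ii), $\E_\tau w_l=\E(w_l\mid b,x'_0)$ is within $SD^{-5}$ of
$\E(w_l\mid b)$ in $L^1$. This gives \eqref{normal} again.

\emph{Selecting $\tau$.} Fix the grid or fibre. For each $\tau$ we build on it a tower $\B^\tau$ of
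height $p-1$, with $E_l\in\B_{2l}^\tau$ for $l<j$. Begin with the labels of the moving point.
Suppose that $E_{l-1}\in\B_{2l-2}^\tau$, where $1\le l<j$. On an atom of $\B^\tau_{2l-2}$ inside
$E_{l-1}$, the partner lies in a fixed atom of $\B_{2l-2}$. Let $g$ have rank $2l-1$. By
\eqref{dep-a} or \eqref{dep-b}, the label of the partner at $g$ is, on this atom, a
$((g\setminus\{0\})\cup\{c\})$-function. That set omits $0$ and has at most $l\le d$ elements, so it
lies in a face of rank $2l$. Append the partner's label to the label of that face, using a fixed
symbol outside $E_{l-1}$. After doing this for every $g$ we have $E_l\in\B^\tau_{2l}$. The width at
rank $2l$ is $K_{2l}K_{2l-1}\le R_{2l}$.

Apply Lemma \ref{select} with $E_q^\tau:=E_{\lfloor q/2\rfloor}$. Join the resulting tower with the
ranks of $\B$ below $p$, to get a tower $\C$ of width at most $R^{+2}$. By \eqref{normal}, outside an
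event of probability $O(1/M_p)$ we have $\frac12\le\E_\tau w_l\le2$ for all $l<j$. At such a moving
point,
\[ \frac{\P_\tau(E_l)}{\P_\tau(E_{l-1})}\ge\frac{\kappa_{l-1}}{4\kappa_l}
   \ge\frac1{4H_{2l-1}^2}\ge\frac1{R_{2l}}, \]
so Lemma \ref{select}(ii) applies. For any bounded $F$ we have
$\E_\tau(w_{j-1}F)=(\E_\tau w_{j-1})\,\E_\tau(F\mid E_{j-1})$. Therefore, at a cost of $O(1/M_p)$, we
may delete $w_{j-1}$ from (A), (B), (C) and evaluate the integrand at the selected value of $\tau$.
The integrand is taken to be zero where that value is undefined.

\emph{Identifying the tests.} On an atom of $\C_{p-1}$ where it is defined, the selected $\tau$ is
constant, and $a,b$ lie in one fixed atom of $\B_{p-1}$. We check that the factors other than $f_e$
form a test. Recall that $0\in e$. Each $g\in\A$ meets $e$ in a proper subset of $e$.

In (A), \eqref{dep-a} shows that $\phi(b)$ is a relative $(V\setminus\{0\})$-function and that
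$\psi(a^c)$ is a relative $(V\setminus\{c\})$-function. Since $c\in e$ or $\psi=1$, we have an
$(e,0)$-test on the grid. In (B), \eqref{dep-b} shows that $\phi(a)$ is a relative
$(V\setminus\{0\})$-function, so we have an $(e,0)$-test on the fibre. Proposition \ref{uniform}
gives both claims.

In (C), each $g\in\A$ omits $c$, and so meets $e\cup\{c\}$ in a proper subset of $e$. By
\eqref{dep-b}, each $I_g(a)$ is a relative $(g\setminus\{0\})$-function, where $g\setminus\{0\}$ has
rank $p-1$, and $\psi(a^c)$ is $\C_{p-1}\vee\Sc_c$-measurable. So we have an $(e,c)$-test.
Proposition \ref{uniform} gives the claim with $I_e-\E(I_e\mid\B_{p-1}\vee\Sc_c)$ in place of $f_e$.
It remains to see that
\[ \E\,|\E(I_e\mid\B_{p-1}\vee\Sc_c)-\pi_e|\le2/M_p . \]
As $c\notin e$, Proposition \ref{indep} lets us replace $\Sc_c$ by $\Y_c$ at a cost of $1/M_p$. What
is left is $\E f_eT$, where $T$ is the sign of $\E(f_e\mid\B_{p-1}\vee\Y_c)$. This $T$ is a relative
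$(V\setminus\{0\})$-function, hence an $(e,0)$-test, and Proposition \ref{uniform} applies once more.
\end{proof}

We can now prove \eqref{goal}. Write $H:=H_p$ and $\N:=\N_c$, and let $0\le\psi\le1$. On the support
of $w_{j-1}$, the functions $\pi_e$ take the same values at $a$ and $b$. By definition,
\[ \E\,w_j\psi(y)=\sum_i\E\,w_{j-1}\frac{\one_{\pi\ge H^{-2}}}{\pi}\,I(a)I(b)\psi(y). \]
We use Lemma \ref{remove} to replace factors $I_e$ by $\pi_e$, one at a time. There are $K_p$
patterns and the coefficients are at most $H^2$, so the total error is $O(K_pH^2/M_p)=O(H^{-7})$. We
write $\approx$ for equality up to such an error.

Let $y=a^c$ with $c\ge1$. Apply (A) to the faces containing $c$. Next enlarge the cutoff, using
$\pi\le\pi_\N$, and sum over the labels of these faces at $b$. Finally apply (C) to the faces of
$\N$. This gives
\begin{align*}
\E\,w_j\psi(a^c)
&\approx\sum_i\E\,w_{j-1}\frac{\one_{\pi\ge H^{-2}}}{\pi_\N}\,I_\N(a)I(b)\psi(a^c)\\
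&\le\sum_{(i_e)_{e\in\N}}\E\,w_{j-1}\frac{\one_{\pi_\N\ge H^{-2}}}{\pi_\N}\,I_\N(a)I_\N(b)\psi(a^c)\\
&\approx\sum_{(i_e)_{e\in\N}}\E\,w_{j-1}\one_{\pi_\N\ge H^{-2}}\,I_\N(a)\psi(a^c)
\ \le\ \E\,w_{j-1}\psi(a^c).
\end{align*}
For $y=b$, remove all of $I(a)$ by (A), absorbing $\psi(b)$ into $\phi(b)$, and sum over $i$. For
$y=a$, remove all of $I(b)$ by (B) in the same way. In every case
\begin{equation}\label{upper}
 \E\,(w_j-w_{j-1})\psi(y)\le O(H^{-7}).
\end{equation}
For the total mass, remove $I(a)$ by (A) and then $I(b)$ by (B). Since $\sum_i\pi=1$,
\begin{equation}\label{lower}
 \E\,w_j\approx\E\,w_{j-1}\sum_i\one_{\pi\ge H^{-2}}\,\pi\ \ge\ (1-K_pH^{-2})\,\E\,w_{j-1}.
\end{equation}
Let $X:=\E(w_j-w_{j-1}\mid y)$. Then $\E|X|=2\E\max(X,0)-\E X$. The first term is controlled by
\eqref{upper} with $\psi=\one_{X>0}$, and the second by \eqref{lower}. As
$K_pH^{-2}\le M_{2j}^{-2}$ and $\E w_{j-1}\le2$, we conclude that
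\[ \Delta_j\le\Delta_{j-1}+O(M_{2j}^{-2})\le1/M_{2j}. \]
This proves \eqref{goal}, and with it Theorems \ref{equi}, \ref{lines} and \ref{main}. \qed

\section{Appendix: Proof of the sampling lemma}

An \emph{array of order $j$} on the index set $\{0,\ldots,N-1\}$ consists of independent samples
$\xi_l(t)\in\Omega_l$ together with random entries $L_e(t)\in\Sigma_e$, for $|e|\le j$ and
$t\in\{0,\ldots,N-1\}^e$. The joint law must be invariant under permuting the indices separately in
each coordinate $l$. We show by induction on $j$ that if $F$ involves only faces of size at most
$j$, and $N$ is large enough in terms of $j,k,K,\eta$, then
\begin{equation}\label{array}
 \E F\big(\xi(0),(L_e(0))_{|e|\le j}\big)\le\val(F)+\eta .
\end{equation}
Lemma \ref{sampling} is the case $j=d+1$, applied to a labelling of the grid chosen uniformly from
among the optimal ones. For $j=-1$ there are no entries, and \eqref{array} is trivial.

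Let $j\ge0$ and $\gamma:=(\eta/2^{k+2})^2$. For $|e|=j$ and $m\ge0$, consider the samples and entries
whose indices lie in $\{0,\ldots,m\}$ in the coordinates of $e$, and in $\{1,\ldots,m\}$ in the other
coordinates. Let $\G_{e,m}$ be generated by all of these except $L_e(0)$. The sum of the conditional
entropies $\mathbf H(L_e(0)\mid\G_{e,m})$ over $|e|=j$ is nonincreasing in $m$ and is at most
$2^k\log K$. So it drops by at most $\gamma$ from $m$ to $m+1$, for some
$m\le\gamma^{-1}2^k\log K$. Fix this $m$.

Let $\G_e^*\supset\G_{e,m}$ be generated by all samples and entries with indices in
$\{0,\ldots,m\}$, except $L_e(0)$. Exchanging $0$ and $m+1$ in each coordinate outside $e$ fixes
$L_e(0)$ and carries $\G_e^*$ into $\G_{e,m+1}$. Hence
\[ \mathbf H(L_e(0)\mid\G_{e,m})-\mathbf H(L_e(0)\mid\G_e^*)\le\gamma . \]
By Pinsker's inequality, replacing $L_e(0)$ by a fresh sample from its conditional law given
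$\G_{e,m}$ changes its joint law with $\G^*_e$ by at most $\sqrt\gamma$. Now $\G_e^*$ determines all
the other arguments of $F$, and contains $\G_{e',m}$ for every $|e'|=j$. We may therefore make these
replacements one after another, with independent randomness. The left-hand side of \eqref{array}
changes by at most $2^{k+1}\sqrt\gamma=\eta/2$.

Condition on the samples $\xi_l(t)$ with $1\le t\le m$. For $|g|<j$ and
$t\in\{0,m+1,\ldots,N-1\}^g$, let $L'_g(t)$ list all entries $L_e(t')$ such that $e\supset g$,
$t'_g=t$, and the other indices of $t'$ lie in $\{1,\ldots,m\}$. With the remaining samples, these
form an array of order $j-1$ on $N-m$ indices. Its entries take at most $K^{2^k(m+1)^k}$ values.

After the conditioning, $\G_{e,m}$ is generated by $\xi(0)_e$ and the $L'_g(0)$ with
$g\subsetneq e$. Averaging $F$ over the fresh samples therefore gives a bounded payoff
$F'(\xi(0),(L'_g(0))_{|g|<j})$; conditional laws are defined arbitrarily on null events. We have
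$\val(F')\le\val(F)$. Indeed, given $g$-functions $L'_g$, one can draw the fresh sample independently
for every face $e$ of size $j$ and every value of $x_e$. This produces random $e$-functions with the
same expected payoff. The induction hypothesis for $F'$, with $\eta/2$ in place of $\eta$, now gives
\eqref{array}.

Each step of the induction raises $\max(2^k,\log K,1/\eta)$ to a power at most $Ck$, and there are
$k$ steps. This gives the stated bound for $N$. \qed

\end{document}
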